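\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F_p}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Eind}{\mathbf E_{\mathrm{ind}}}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Rank of Signed Random Regular Matrices of Every Degree}
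\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a uniformly random $n\times n$ zero-one matrix with $d$ ones in
each row and column, and let $\Xi$ be an independent matrix of uniform signs.
We prove that, with an absolute constant $c>0$,
\[
 \P\{\rank(A\circ\Xi)\le n-k\}\le\exp\bigl(-ckd\log(en/d)\bigr),
 \qquad 3\le d\le n,\quad 1\le k\le n.
\]
Such a bound was known only for $d$ proportional to $n$. The exponent has the
optimal order for every $d\ne n-1$. The same method gives
$\P\{\rank(A)\le n-k\}\le\binom nd^{-ck}$ for large $n$ and all
$3\le d\le n-3$, which proves a conjecture of Cook. Both bounds follow from an
asymptotic formula for the expected size of the kernel modulo a large prime.
\end{abstract}

\maketitle

\section{Introduction}

Write $\M_{n,d}$ for the collection of zero-one matrices of order $n$ having
exactly $d$ ones in each row and each column. Choose $A\in\M_{n,d}$ uniformly,
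and multiply its entries by those of an independent matrix $\Xi$ of i.i.d.\
uniform signs. The result $B:=A\circ\Xi$ is the signed adjacency matrix of a
random $d$-regular digraph, with loops permitted.

Cook \cite{Cook} proved that $B$ is singular with probability $O(d^{-1/4})$
when $d\ge C\log^2n$. For $d$ proportional to $n$, Ferber, Jain, Luh, and
Samotij \cite{FJLS} improved this to $\exp(-n^c)$. The closest result to ours
is due to Liang, Shi, Yu, and Yu \cite{LSYY}: for fixed $\lambda>0$,
\begin{equation}\label{eq:old}
 \P\{\rank(B)\le n-k\}\le e^{-c_\lambda nk}
 \qquad\text{if }\min(d,n-d)\ge\lambda n,\quad 1\le k\le n.
\end{equation}

For $d=n$ the entries of $B$ are independent. In this case Kahn, Koml\'os, and
Szemer\'edi \cite{KKS} found the first exponential bound on the singularity
probability, Tikhomirov \cite{Tik} found its rate, and Hu, Song, and Wu
\cite{HSW} found its asymptotics. The bound $e^{-cnk}$ for corank $k$ was
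proved by Rudelson \cite{Rud} for $k\le c\sqrt n$ and by Hunter, Kwan,
Sauermann, and Sawhney \cite{HKSS} for all $k$. Polavarapu \cite{Pol} extended
it to general independent entries.

Our main result removes the density assumption from \eqref{eq:old} and
identifies the dependence on $d$. Throughout the paper,
\[
 h:=d\log(en/d).
\]
Up to an absolute factor, $h$ is the logarithm of the number $2^d\binom nd$ of
possible rows of $B$.

\begin{theorem}\label{thm:rank}
There is an absolute constant $c>0$ such that, for all $3\le d\le n$ and
$1\le k\le n$,
\[
 \P\{\rank(A\circ\Xi)\le n-k\}\le e^{-ckh}.
\]
\end{theorem}

The order of the exponent cannot be improved.

\begin{proposition}\label{prop:lower}
There is an absolute constant $C$ such that the following holds for large $n$
and $1\le k\le n/20$. If $3\le d\le n$ and $d\ne n-1$, then
$\P\{\rank(B)\le n-k\}\ge e^{-Ckh}$. If $3\le d\le n/2$, then also
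$\P\{\rank(A)\le n-k\}\ge e^{-Ckh}$.
\end{proposition}

\begin{remark}
For $k>n/20$ these lower bounds hold whenever the event is nonempty, because
each value of $A$ or $B$ has probability at least $e^{-2nh}$. The excluded
degrees are true exceptions. If $d=2$, then $B$ splits into cycles, each
singular with probability $1/2$, and $B$ is singular with probability tending
to one. If $d=n-1$ and $n$ is even, then $B$ is always invertible modulo $2$.
We do not determine the best constant in Theorem~\ref{thm:rank}. For $d=n$ and
general $k$, this is the subject of a conjecture stated in \cite{HKSS}.
\end{remark}

The method also applies to $A$ itself. Cook \cite{Cook} and Litvak, Lytova,
Tikhomirov, Tomczak-Jaegermann, and Youssef \cite{LLTTY} showed that $A$ is
invertible with probability tending to one when $\min(d,n-d)\to\infty$. Fixed
$d\ge3$ was settled by Huang \cite{Huang}; see also M\'esz\'aros \cite{Mes},
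Nguyen and Wood \cite{NW}, and the bound $n^{-1/3+o(1)}$ of Nguyen and Pan
\cite{NP}. For $\min(d,n-d)\ge\lambda n$, Jain, Sah, and Sawhney \cite{JSS}
proved an exponential singularity bound, and Liang, Yu, and Yu \cite{LYY} proved
the analogue of \eqref{eq:old}. Cook \cite[Section~1.2]{Cook} conjectured a
singularity bound $Cn^{-c}$ for all $3\le d\le n-3$. Our second result implies
this conjecture. Its exponent has the optimal order, by
Proposition~\ref{prop:lower}.

\begin{theorem}\label{thm:unsigned}
There is an absolute constant $c>0$ such that, for large $n$ and all
$3\le d\le n-3$ and $1\le k\le n$,
\[
 \P\{\rank(A)\le n-k\}\le\binom nd^{-ck}.
\]
\end{theorem}

Both theorems follow from an estimate for the kernel over $\F$, which we
denote by $\ker_p$. Huang \cite{Huang} proved an estimate of this kind for the
unsigned configuration model, with $d$ fixed and $p$ at most a small power of $n$.

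\begin{theorem}\label{thm:field}
There is an absolute constant $c>0$ such that the following holds for large $n$,
all $3\le d\le n$, and every odd prime $p\le e^{ch}$.
\begin{enumerate}
\item $\bigl|\E|\ker_pB|-2\bigr|\le e^{-ch}$.
\item If $d\le n/2$ and $p\nmid d$, then
$\bigl|\E|\ker_pA|-2\bigr|\le e^{-ch}$.
\end{enumerate}
\end{theorem}

\subsection{Proof strategy}

Markov's inequality turns Theorem~\ref{thm:field} into a rank bound for all $k$
at once. The idea of counting kernel vectors modulo $p$ is taken from
\cite{Huang}. Fourier inversion writes the expected count as
$p^{-n}\sum_{x,y}\hmu(x,y)$, where $\hmu(x,y)=\E\exp(2\pi\mathrm i\,y^TBx/p)$.
The terms with $x$ or $y$ sparse count sparse kernel vectors, and they produce
the main term $2$. We bound all other terms in absolute value.

The signs make $\hmu(x,y)$ exponentially small in an energy, which measures
the distance of the numbers $2y_ix_j/p$ from the integers. This gains only a
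constant factor per nonzero entry. To reach primes of size $e^{ch}$ we need a
power of $d/n$ per entry, and that must come from the support. We obtain it by
permuting the columns met by a small block of rows, which expresses $\hmu$
through permanents. An entropy argument then bounds $\sum|\hmu|^{2/3}$ and
disposes of the pairs of large energy. The pairs of small energy are counted by
means of sets determined by a short sample of their coordinates.

Several tools are borrowed. The switchings follow McKay \cite{McKay} and Cook
\cite{Cook}. The H\"older inequality for permutations is due to Carlen, Lieb,
and Loss \cite{CLL} and to Barthe, Cordero-Erausquin, Ledoux, and Maurey
\cite{BCLM}. Creating approximate independence by conditioning on a few
coordinates is the pinning argument of Montanari \cite{Mon} and of Raghavendra
and Tan \cite{RT}. The interpolation in Section~\ref{sec:fourier} is the one
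behind Hirschman's uncertainty principle \cite{Hir}, and the use of sumsets in
Section~\ref{sec:count} follows Hal\'asz \cite{Hal}. The only rank estimate we
quote is that of \cite{Pol}, which builds on \cite{HKSS}.

\subsection{Notation}

Let $T_i$ be the support of the $i$-th row of $A$. A \emph{switching} replaces
a $2\times2$ submatrix that is a permutation matrix by the other permutation
matrix. For $u\in\F$, set
\[
 e_p(u):=e^{2\pi\mathrm iu/p},\qquad \varrho(u):=\dist(2u/p,\mathbb Z)^2.
\]
The function $\sqrt\varrho$ is subadditive and vanishes only at $0$. The
operator norm is $\|\cdot\|$, and $H$ denotes Shannon entropy.

We fix a large absolute constant $R_0$ and set
\[
 R:=n/d,\qquad \eta:=\max(R,R_0)^{-1/1000},\qquad\delta:=\eta^{1/4}.
\]
The constants $C,c>0$ are absolute and do not depend on $R_0$, so $\eta$ may be
assumed small in terms of them. The constants $c'>0$ may depend on $R_0$, and
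$n$ is large in terms of $R_0$. We assume that $p\le e^{c_0h}$ is an odd prime,
where $c_0$ is so small in terms of $R_0$ that
\begin{equation}\label{eq:p}
 p\le\eta^{-d/100},\qquad \log p\le\eta^5\sqrt{nd},\qquad
 \log p\le\eta^5d\ \text{ if }R<R_0.
\end{equation}
Note that $\log n\le h\le n$ and $\min\{d\log(1/\eta),\eta^5n\}\ge c'h$. A
vector in $\F^n$ is \emph{sparse} if it has at most $\delta^2n$ nonzero
coordinates.

\subsection{Organization}

Section~\ref{sec:prelim} compares the regular model with independent models.
Section~\ref{sec:fourier} estimates the Fourier coefficients, and
Section~\ref{sec:count} counts the pairs of small energy.
Section~\ref{sec:rank} proves Theorem~\ref{thm:field}(i),
Theorem~\ref{thm:rank}, and Proposition~\ref{prop:lower}.
Section~\ref{sec:unsigned} treats the unsigned matrix.

\section{Preliminaries}\label{sec:prelim}

Uniformly for $1\le d\le2n/3$, as $n\to\infty$,
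\begin{equation}\label{eq:enum}
 |\M_{n,d}|=(e^{-1/2}+o(1))\binom nd^{2n}\Big/\binom{n^2}{nd}.
\end{equation}
This is due to McKay and Wang \cite{MW} in the sparse range, to Canfield and
McKay \cite{CM} in the dense range, and to Liebenau and Wormald \cite{LW} in
between.

Order the ones in each row of $A$ uniformly at random. This assigns a column
\emph{label} $j_s\in[n]$ to each \emph{slot} $s\in[n]\times[d]$. The row of
the slot $s$ is denoted by $i(s)$. We write $\Eind$ for expectation in the
model where all labels are independent and uniform on $[n]$.

\begin{lemma}\label{lem:local}
Fix $\ell$ rows, where $\ell+2d\le n/2$. Conditional on $\ell-1$ of them, the
remaining row has any prescribed support with probability at most
$d!\,(n-\ell-2d)^{-d}$. Consequently, every function $f\ge0$ of the labels in
these rows satisfies
\[
 \E f\le\exp\bigl(2\ell d(\ell+2d)/n\bigr)\,\Eind f.
\]
\end{lemma}

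\begin{proof}
Let $i$ be the remaining row. Condition further on the presence of $t<d$
specified ones in row $i$, and let $j$ be another column. If $A_{ij}=1$, at
least $nd-\ell d-2d^2$ positions $(i',j')$ outside the $\ell$ rows satisfy
$A_{i'j'}=1$ and $A_{ij'}=A_{i'j}=0$. Switching on $\{i,i'\}\times\{j,j'\}$
preserves the conditioning, and each matrix is produced in at most $(d-t)d$
ways. Hence $A_{ij}=1$ has conditional probability at most
$(d-t)/(n-\ell-2d)$. Multiplying over $t$ proves the first assertion. Thus each
sequence of $\ell d$ labels has probability at most $(n-\ell-2d)^{-\ell d}$,
which gives the second.
\end{proof}

\begin{lemma}\label{lem:tilt}
For all $1\le d\le n$ and all $f_{ij}\in[0,1]$,
\[
 \E\exp\Bigl(-\sum_{i,j}A_{ij}f_{ij}\Bigr)
 \le\exp\Bigl(-e^{-2}\frac dn\sum_{i,j}f_{ij}\Bigr).
\]
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$, let $\P_\tau$ be the law on $\M_{n,d}$ proportional to
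$\exp(-\tau\sum A_{ij}f_{ij})$. Fix $j$ and $i\ne i'$. The switchings in rows
$i,i'$ that involve column $j$ join the matrices with $(A_{ij},A_{i'j})=(0,1)$
to those with $(A_{ij},A_{i'j})=(1,0)$. On either side a matrix admits exactly
$|T_i\setminus T_{i'}|\ge1$ such switchings, and they preserve this number. A
switching changes the weight by a factor of at most $e^2$. Therefore
\[
 \P_\tau\{A_{ij}=1,\ A_{i'j}=0\}\ge e^{-2}\,\P_\tau\{A_{ij}=0,\ A_{i'j}=1\}.
\]
Put $\pi:=\P_\tau\{A_{ij}=1\}$. Summing over $i'$ gives
$(n-d)\pi\ge e^{-2}d(1-\pi)$, so $\pi\ge e^{-2}d/n$. The derivative of
$\log\E\exp(-\tau\sum A_{ij}f_{ij})$ is $-\sum f_{ij}\P_\tau\{A_{ij}=1\}$, and
we integrate it over $[0,1]$.
\end{proof}

The next comparison involves all rows at once.

\begin{lemma}\label{lem:holder}
Let $b,d\le n/2$. Let $\beta$ range over a family of disjoint sets of $b$ rows,
and let $f_\beta\ge0$ depend only on the labels in $\beta$. Then
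\[
 \E\prod_\beta f_\beta\le Ce^{4d^2+bd}\prod_\beta(\Eind f_\beta^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be a uniform permutation of $[n]\times[d]$, and give the slot $s$
the first coordinate of $\sigma(s)$ as its label. Conditioning on distinct
labels within each row gives the labels of $A$. By \eqref{eq:enum}, this
condition has probability
\[
 |\M_{n,d}|(d!)^{2n}/(nd)!\ge c(1-d/n)^{2nd}\ge ce^{-4d^2}.
\]
The labels that $\sigma$ gives to one set $\beta$ have density at most
$e^{b^2d/n}$ with respect to independent labels, and there are at most $n/b$
sets. It thus suffices to show
$\E_\sigma\prod f_\beta\le\prod(\E_\sigma f_\beta^2)^{1/2}$. This is a case of
the inequalities in \cite{BCLM}, and we recall the proof.

Let $Lf(\sigma):=\sum_\tau(f(\sigma\tau)-f(\sigma))$, where $\tau$ ranges over
transpositions of slots. We may assume that no $f_\beta$ vanishes identically.
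For $t>0$, the function $g_\beta:=e^{tL}f_\beta^2$ is positive and depends only
on the values of $\sigma$ on the slots of $\beta$. For each $\tau$, at most two
of the ratios $r_{\beta\tau}:=g_\beta(\sigma\tau)/g_\beta(\sigma)$ differ from
$1$. Hence $g:=\prod_\beta\sqrt{g_\beta}$ satisfies
\[
 \partial_tg=g\sum_\tau\sum_\beta\frac{r_{\beta\tau}-1}2
 \ge g\sum_\tau\Bigl(\prod_\beta\sqrt{r_{\beta\tau}}-1\Bigr)=Lg.
\]
So $\E_\sigma g$ is nondecreasing in $t$. Compare its limits at $0$ and
$\infty$.
\end{proof}

We quote \cite[Theorem~1.1]{Pol} in the following form. If an $s\times s$
matrix has independent real entries with all atoms of mass at most $3/4$, then
its rank is at most $s-k$ with probability at most $e^{-csk}$, for all
$1\le k\le s$. It enters only through the next lemma.

\begin{lemma}\label{lem:seed}
There is an absolute constant $C_1$ such that, for every integer
$s\ge C_1\log p$,
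\[
 \sum_{z,w\in\F^s}\exp\Bigl(-10\sum_{i,j\le s}\varrho(w_iz_j)\Bigr)\le p^ss^s.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be $s\times s$ with i.i.d.\ entries equal to $0,1,-1$ with
probabilities $3/4,1/8,1/8$. Since
$\E e_p(2u\Lambda_{11})=1-\frac12\sin^2(2\pi u/p)\ge e^{-10\varrho(u)}$, Fourier
inversion bounds the sum by $p^s\,\E|\ker_p\Lambda|$. Let $k$ and $k_p$ be the
coranks of $\Lambda$ over $\mathbb Q$ and $\F$. A nonzero minor of order $s-k$
is divisible by $p^{k_p-k}$, and its absolute value is at most $s^{s/2}$ by
Hadamard's inequality. Hence
$\E p^{k_p}\le s^{s/2}\sum_{k\ge0}p^ke^{-csk}\le2s^{s/2}\le s^s$.
\end{proof}

\section{Fourier coefficients on regular supports}\label{sec:fourier}

We treat both models together. Let $\chi(u):=\cos(2\pi u/p)$ in the signed
model and $\chi(u):=e_p(u)$ in the unsigned model. For $x,y\in\F^n$, set
\[
 \hmu(x,y):=\E\prod_{(i,j):A_{ij}=1}\chi(y_ix_j).
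\]
This equals $\E e_p(y^TBx)$ or $\E e_p(y^TAx)$, respectively. It is symmetric
in $x,y$ and invariant under permuting the coordinates of either vector. For
$z\in\F^m$ and $t\in\F$, define
\[
 \phi_z(t):=\frac1m\sum_{j\le m}e_p(tz_j),\qquad
 \En_z(t):=\frac1m\sum_{j\le m}\varrho(tz_j).
\]

\begin{definition}[Energy]
The \emph{energy} of a pair is $\En(x,y):=n^{-2}\sum_{i,j}\varrho(y_ix_j)$. The
pair is \emph{damped} if
\begin{equation}\label{eq:damped}
 |\hmu(x,y)|\le\exp\bigl(-c_1nd\,\En(x,y)\bigr).
\end{equation}
Here $c_1\in(0,1/2]$ is a fixed absolute constant, no larger than the constant
in Lemma~\ref{lem:unsigned-energy}.
\end{definition}

In the signed model every pair is damped. This follows from
Lemma~\ref{lem:tilt} and $|\cos(2\pi u/p)|\le e^{-4\varrho(u)}$. The aim of this
section and the next is the following bound.

\begin{proposition}\label{prop:main}
In either model, the sum of $|\hmu(x,y)|$ over all damped pairs in which
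neither vector is sparse is at most $p^{n-2}e^{-\eta^5n}$.
\end{proposition}

\subsection{Blocks of rows}

Let $K$ be a complex $n\times n$ matrix, and let $\beta$ be a set of $b$ rows,
called a \emph{block}. For a set $U$ of slots in $\beta$, put
\[
 P_U:=\frac1{|U|!}\per\bigl(K_{i(s),j_{s'}}\bigr)_{s,s'\in U},
 \qquad P_\varnothing:=1.
\]
Let $F$ be the set of slots of $\beta$ whose label occurs more than once in
$\beta$, and let $F^c$ consist of the other slots of $\beta$. Define
\[
 \Phi_\beta:=P_{F^c}\prod_{s\in F}K_{i(s),j_s}.
\]
Permuting the labels in $F^c$ preserves $F$ and produces another matrix in
$\M_{n,d}$. It therefore preserves the law of the labels, and it can be done
independently in disjoint blocks. If disjoint blocks cover all but $\ell$ rows,
and $|K_{ij}|\le q_0$ in those $\ell$ rows, it follows that
\begin{equation}\label{eq:blocks}
 \Bigl|\E\prod_{A_{ij}=1}K_{ij}\Bigr|\le q_0^{\ell d}\,\E\prod_\beta|\Phi_\beta|.
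\end{equation}
Let $K_\beta$ be the $b\times n$ submatrix with rows in $\beta$, and set
$G_\beta:=K_\beta K_\beta^*/(bn)$ and $D:=bd$.

\begin{lemma}\label{lem:block}
Suppose that $b\le R$, that the entries of $K_\beta$ have modulus at most $q$,
that $\|G_\beta\|\le\gamma$ with $\gamma\ge1$, and that $\tr G_\beta\le\tau$ with
$\tau$ a positive integer. Then
\[
 \Eind|\Phi_\beta|^2\le\gamma^D(D+1)^{\tau-1}\exp\bigl(6q^2D\sqrt{b/R}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $U$ and put $u:=|U|$. Let $\zeta$ be a standard complex Gaussian vector in
$\mathbb C^n$, let $g_s:=n^{-1/2}\sum_jK_{i(s),j}\zeta_j$, and let
$\Gamma:=(\E g_s\overline{g_{s'}})_{s,s'\in U}$. Expanding the square gives
$\Eind|P_U|^2=\per(\Gamma)/u!$. By Wick's formula and the AM--GM inequality,
for $u\ge1$,
\[
 \per\Gamma=\E\prod_{s\in U}|g_s|^2\le(D/u)^u\,\E(\zeta^*S\zeta)^u,
 \qquad S:=K_\beta^*K_\beta/(bn).
\]
The number $\E(\zeta^*S\zeta)^u/u!$ is the coefficient of $t^u$ in
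\[
 \det(I-tS)^{-1}=\exp\Bigl(\sum_{\ell\ge1}t^\ell\tr(S^\ell)/\ell\Bigr).
\]
Since $\tr(S^\ell)=\tr(G_\beta^\ell)\le\tau\gamma^\ell$, it is at most the
coefficient of $t^u$ in $(1-\gamma t)^{-\tau}$, which is at most
$\gamma^D(D+1)^{\tau-1}$. Using $(D/u)^u\le e^{D-u}$, we obtain
\[
 \Eind|P_U|^2\le e^{D-u}\gamma^D(D+1)^{\tau-1}.
\]
This also holds for $u=0$.

Now fix a possible value of $F$. For it to occur, at least half of the slots in
$F$ must repeat the label of an earlier slot in $F$. That event is independent
of $P_{F^c}$ and has probability at most $2^{|F|}(D/n)^{|F|/2}$, where
$D/n=b/R$. Summing over $F$ gives
\[
 \Eind|\Phi_\beta|^2\le\gamma^D(D+1)^{\tau-1}
 \bigl(1+2eq^2\sqrt{b/R}\bigr)^D.\qedhere
\]
\end{proof}

\subsection{A fractional moment}

Since $A$ is regular, rescaling the rows and columns of $(\chi(y_ix_j))$
multiplies $\hmu(x,y)$ by a deterministic factor. We choose a scaling which
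cancels the entropy of $(x,y)$.

\begin{proposition}\label{prop:moment}
If $R\ge R_0$, then
$Z:=\sum_{x,y}|\hmu(x,y)|^{2/3}\le p^n\exp(\eta^5nd)$.
\end{proposition}

\begin{proof}
Here $n\ge R=\eta^{-1000}$. Let $(x,y)$ be random with law $|\hmu|^{2/3}/Z$, so
that
\begin{equation}\label{eq:gibbs}
 \log Z=H(x,y)+\tfrac23\E\log|\hmu(x,y)|.
\end{equation}
This law is invariant under permuting the coordinates of either vector.

\emph{Step 1: conditioning.}
Let $\mathcal F_m$ be generated by $x_1,\dots,x_m,y_1,\dots,y_m$, and put
$H_m:=H(x_{m+1}\mid\mathcal F_m)+H(y_{m+1}\mid\mathcal F_m)$. This sequence is
nonincreasing and lies in $[0,2\log p]$. By \eqref{eq:p} and the pigeonhole
principle, some $m\le\eta^{50}n$ satisfies $H_m-H_{m+2}\le\eta^{100}$. Fix this
$m$, and let $\nu,\nu'$ be the conditional laws of $x_{m+1},y_{m+1}$ given
$\mathcal F_m$.

Take indices $j\ne j'$ and $i\ne i'$, all greater than $m$. By the chain rule
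and exchangeability, $H(x_j,x_{j'},y_i,y_{i'}\mid\mathcal F_m)\ge2H_{m+2}$. So
the conditional law $\mathcal L$ of this quadruple has expected relative entropy
at most $2\eta^{100}$ with respect to the product of its marginals. Pinsker's
inequality gives
\begin{equation}\label{eq:pin}
 \E\,d_{\mathrm{TV}}(\mathcal L,\nu\otimes\nu\otimes\nu'\otimes\nu')\le\eta^{50}.
\end{equation}

\emph{Step 2: scaling.}
Put $\bar\nu:=\max(\nu,\eta^6/p)$ and $\bar\nu':=\max(\nu',\eta^6/p)$. These
functions are at most $1$ and have total mass at most $1+\eta^6$. By Jensen's
inequality $H(\nu)\le\sum_u\nu(u)\log(1/\bar\nu(u))+\eta^6$, and likewise for
$\nu'$. Since $H(x,y)\le2m\log p+(n-m)H_m$, we get
\begin{equation}\label{eq:entropy}
 H(x,y)\le C\eta^6nd+\E W,\qquad
 W:=\sum_j\log\frac1{\bar\nu(x_j)}+\sum_i\log\frac1{\bar\nu'(y_i)}.
\end{equation}
Let $\theta:=3/(2d)$. As $d\ge3$, we have $\theta\le1/2$. Define
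\[
 K(t,u):=\bigl(p\,\bar\nu'(t)\bar\nu(u)\bigr)^{-\theta}\chi(tu),\qquad
 \widehat K:=\E_A\prod_{A_{ij}=1}K(y_i,x_j).
\]
By \eqref{eq:p}, $|K|\le p^\theta\eta^{-12\theta}\le q:=\eta^{-7}$. Regularity
of $A$ gives $\frac23\log|\widehat K|=\frac23\log|\hmu|+W-n\log p$. Together
with \eqref{eq:gibbs} and \eqref{eq:entropy}, this yields
\begin{equation}\label{eq:Z}
 \log Z\le n\log p+C\eta^6nd+\tfrac23\E\log|\widehat K|.
\end{equation}

The operator $T:L^2(\nu)\to L^2(\nu')$ with kernel $K$ has norm at most $1$. To
see this, consider the $p\times p$ matrices with entries
\[
 \sqrt{\nu'(t)\nu(u)}\,\bigl(p\,\bar\nu'(t)\bar\nu(u)\bigr)^{-z}\chi(tu),
 \qquad 0\le\operatorname{Re}z\le1/2.
\]
For $\operatorname{Re}z=0$ the Hilbert--Schmidt norm is at most $1$. For
$\operatorname{Re}z=1/2$ the operator norm is at most $1$, because the matrix
$(\chi(tu))$ has norm at most $\sqrt p$. Apply the three lines theorem at
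$z=\theta$.

\emph{Step 3: blocks.}
Let $b:=\lceil\eta^{-50}\rceil$. Divide the rows $i>m$ into blocks of size $b$,
so that at most $m+b\le2\eta^{50}n$ rows are uncovered in total. Form $G_\beta$
from the matrix $(K(y_i,x_j))$, and put $\gamma_\beta:=\max(1,\|G_\beta\|)$. We
have $\tr G_\beta\le q^2$. By \eqref{eq:blocks} and
Lemmas~\ref{lem:holder} and~\ref{lem:block},
\begin{align*}
 \log|\widehat K|&\le(m+b)d\log q+C(d^2+bd)\\
 &\qquad+\sum_\beta\Bigl(D\log\gamma_\beta+q^2\log(D+1)+6q^2D\sqrt{b/R}\Bigr)\\
 &\le C\eta^{11}nd+D\sum_\beta\log\gamma_\beta.
\end{align*}
In view of \eqref{eq:Z}, it remains to show $\E\log\gamma_\beta\le C\eta^{11}$.

Let $k_i:=K(y_i,\cdot)\in L^2(\nu)$ and
$G^0:=b^{-1}(\langle k_i,k_{i'}\rangle)_{i,i'\in\beta}$. Then
$\|G_\beta-G^0\|_\HS^2$ is the average, over $i,i'\in\beta$ and $j,j'\in[n]$, of
$\psi_{ii'}(x_j)\overline{\psi_{ii'}(x_{j'})}$, where
\[
 \psi_{ii'}(u):=k_i(u)\overline{k_{i'}(u)}-\langle k_i,k_{i'}\rangle.
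\]
These functions are bounded by $2q^2$ and have $\nu$-mean zero. By
\eqref{eq:pin}, each term with $i\ne i'$, $j\ne j'$, and $j,j'>m$ has expectation
$O(q^4\eta^{50})$. The other terms form a fraction $O(\eta^{50})$ of the total.
Thus $\E\|G_\beta-G^0\|_\HS^2\le Cq^4\eta^{50}$.

Next, $G^0$ has the same norm as the operator
$b^{-1}\sum_{i\in\beta}k_ik_i^*$ on $L^2(\nu)$. The mean $V$ of $k_ik_i^*$ for
$y_i\sim\nu'$ has norm $\|T\|^2\le1$. Expanding the square and using
\eqref{eq:pin} for $i\ne i'$ gives
\[
 \E\Bigl\|\frac1b\sum_{i\in\beta}(k_ik_i^*-V)\Bigr\|_\HS^2\le Cq^4\eta^{50}.
\]
Therefore $\E\log\gamma_\beta\le\E(\|G_\beta\|-1)_+\le Cq^2\eta^{25}=C\eta^{11}$.
\end{proof}

\subsection{Generic rows}

A pair of small energy may still have a few coordinates that range over all of
$\F$. We show that cancellation pays for each of them.

\begin{definition}[Generic row]\label{def:generic}
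Row $i$ is \emph{generic} for $(x,y)$ if
\begin{enumerate}
\item $\En_x(y_i)\ge1/100$, and
\item at least $n/2$ indices $i'$ satisfy
$\max_\pm|\phi_x(y_i\pm y_{i'})|\le3\eta$.
\end{enumerate}
Generic columns are defined by exchanging $x$ and $y$. Let $r(x,y)$ be the
larger of the number of generic rows and the number of generic columns.
\end{definition}

Condition (i) implies $r(x,y)\le100n\,\En(x,y)$.

\begin{lemma}\label{lem:generic}
If $(x,y)$ is damped and $\En(x,y)\le\eta^4$, then
$|\hmu(x,y)|\le p^{-4r(x,y)}$.
\end{lemma}

\begin{proof}
Put $r:=r(x,y)$. If $R<R_0$, then \eqref{eq:damped} and \eqref{eq:p} give
$|\hmu|\le e^{-c_1dr/100}\le p^{-4r}$.

Let $R\ge R_0$. By symmetry we may assume that there are $r\ge1$ generic rows.
Put $b:=\lfloor1/\eta\rfloor$, so that $br\le100\eta^3n$. We can greedily choose
$r$ disjoint blocks, each consisting of one generic row $i$ and $b-1$
nongeneric rows $i'$ as in condition (ii). Let $K$ be the matrix
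$(\chi(y_ix_j))$ with its generic rows multiplied by $\sqrt b$.

Consider $G_\beta$ for one block. The diagonal entry at the generic row is at
most $1$. The submatrix on the other rows has trace and norm at most $1$. By
(ii), the remaining entries have modulus at most $3\eta/\sqrt b$. Thus
$\|G_\beta\|\le1+3\eta$ and $\tr G_\beta\le2$. Lemma~\ref{lem:block}, with
$q=\sqrt b$, gives $\Eind|\Phi_\beta|^2\le C^db$.

Lemma~\ref{lem:local} applies to the $br$ rows in the blocks, with a loss of at
most $e^{dr}$. By \eqref{eq:blocks},
\[
 b^{dr/2}|\hmu(x,y)|\le e^{dr}\prod_\beta\Eind|\Phi_\beta|\le C^{dr}b^{r/2}.
\]
Since $d\ge3$, we conclude that
$|\hmu|\le(Cb^{-1/3})^{dr}\le\eta^{dr/4}\le p^{-4r}$.
\end{proof}

\section{Pairs of small energy}\label{sec:count}

\begin{proposition}\label{prop:count}
Let $0<\eps\le\eta^2$ and $r\ge0$. The number of pairs $(x,y)$ such that neither
vector is sparse, $\En(x,y)\le\eps^2$, and $r(x,y)=r$ is at most
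\[
 p^{n+r}\bigl(C\eps^{1/8}d^{1/32}\bigr)^n\exp(\eta nd\eps^2).
\]
\end{proposition}

\begin{proof}
We may assume $r\le100\eps^2n$. Let $s:=\lceil C_2\log p\rceil$, where
$C_2\ge C_1$ is a large absolute constant, and let
$m:=s\lceil\eta^{-2}\rceil$. By \eqref{eq:p},
\begin{equation}\label{eq:ms}
 m\le C\eta^3n,\qquad 1000ms\le\eta nd,\qquad s^m\le d^{n/32}.
\end{equation}

\emph{Step 1: the sample.}
Let $z$ and $w$ consist of the first $m$ coordinates of $x$ and $y$. Let
$\Delta\subset[m]^2$ be the union of $m/s$ disjoint diagonal squares of side
$s$. Consider the following conditions, together with those obtained by
exchanging $(x,z)$ and $(y,w)$.
\begin{enumerate}[label=(\alph*)]
\item $|\phi_z-\phi_x|\le\eta$ and $|\En_z-\En_x|\le\eta$ everywhere on $\F$.
\item For each $t\in\F$: if $\max_\pm|\phi_x(t\pm y_{i'})|>3\eta$ for more than
$n/2$ indices $i'$, then this holds for at least $m/4$ indices $i'\le m$.
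\item $\sum_i\En_z(y_i)\le100\eps^2n$ and
$\sum_{(i,j)\in\Delta}\varrho(w_iz_j)\le100ms\eps^2$.
\end{enumerate}
Permute the coordinates of $x$ and $y$ independently at random. Then all these
conditions hold with probability at least $1/2$. For (a) and (b), use
Hoeffding's inequality for sampling without replacement and a union bound over
$t$. For (c), use Markov's inequality. The set being counted is invariant under
such permutations, so at the cost of a factor $2$ we may impose the conditions.

By (c), Lemma~\ref{lem:seed}, and \eqref{eq:ms}, the number of possible samples
$(z,w)$ is at most
\begin{equation}\label{eq:samples}
 e^{1000ms\eps^2}(p^ss^s)^{m/s}\le p^md^{n/32}\exp(\eta nd\eps^2).
\end{equation}
Fix a sample that arises from at least one pair. The sets defined in the next
two steps depend only on $(z,w)$.

\emph{Step 2: typical coordinates.}
Define
\begin{gather*}
 S:=\{t:\En_z(t)\le\eps\},\qquad S_1:=\{t:\En_z(t)\le\eta\},\\
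 S^*:=\Bigl\{u:\frac1{|S_1|}\sum_{t\in S_1}\varrho(tu)\le\frac1{100}\Bigr\}.
\end{gather*}
Call row $i$ \emph{exceptional} if $y_i\notin S$. By (c), at most
$100\eta^2n$ rows are exceptional. As $y$ is not sparse, $S$ contains a nonzero
element as well as $0$.

By (a), $\En_x\le2\eta$ on $S_1$. As $x$ is not sparse, the mean of $\En_x$ over
$\F$ is at least $\sqrt\eta/14>2\eta$, so $S_1\ne\F$. Let
$\ell:=\lfloor\eps^{-1/4}\rfloor$. The function $\sqrt{\En_z}$ is subadditive
and $\ell^2\eps\le\eta$, so $S_1$ contains the $\ell$-fold sumset of $S$. The
Cauchy--Davenport theorem gives $|S_1|\ge\ell(|S|-1)+1\ge\ell|S|/2$.

For $u\in S^*$, the average of $e_p(2tu)$ over $t\in S_1$ has real part at least
$1-2\pi^2/100>0.8$. By Parseval's identity, $|S^*|\le2p/|S_1|$. Hence
\begin{equation}\label{eq:S}
 |S|\,|S^*|\le4p/\ell.
\end{equation}
Since $\En_x\le2\eta$ on $S_1$, all but at most $200\eta n$ of the $x_j$ lie in
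$S^*$.

\emph{Step 3: exceptional coordinates.}
Let $\Sigma:=\{t:|\phi_z(t)|\ge2\eta\}$, which contains $0$. Let $\Sigma^+$
consist of all $t$ such that either $2t\in\Sigma$, or at least $m/4$ indices
$i'\le m$ have $t+w_{i'}\in\Sigma$ or $t-w_{i'}\in\Sigma$. Double counting gives
$|\Sigma^+|\le9|\Sigma|$.

Every nongeneric row has $y_i\in\Sigma^+$. Indeed, if condition (i) of
Definition~\ref{def:generic} fails, then $\operatorname{Re}\phi_x(2y_i)>0.8$, and
$2y_i\in\Sigma$ by (a). If condition (ii) fails, use (b) and (a).

Now set
\[
 g(u):=\operatorname{Re}\frac1{|\Sigma|}\sum_{t\in\Sigma}
 \frac{\overline{\phi_z(t)}}{|\phi_z(t)|}\,e_p(tu),\qquad
 \Sigma^*:=\{u:g(u)\ge\eta/2\}.
\]
We have $g\le1$, and $n^{-1}\sum_jg(x_j)\ge\eta$ by (a). So at least $\eta n/2$
of the $x_j$ lie in $\Sigma^*$. Parseval's identity gives
$\sum_ug(u)^2\le p/|\Sigma|$, whence
\begin{equation}\label{eq:Sigma}
 |\Sigma^+|\,|\Sigma^*|\le36p/\eta^2.
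\end{equation}
Exchanging $z$ and $w$ defines exceptional columns and sets
$\widetilde S,\widetilde S^*,\widetilde\Sigma^+,\widetilde\Sigma^*$ with the
corresponding properties.

\emph{Step 4: encoding.}
To each row $i>m$ we assign a set containing $y_i$, and to each column $j>m$ a
set containing $x_j$.

First assign $\F$ to exactly $r$ rows and $r$ columns, including all generic
ones with index greater than $m$. Suppose that $a$ exceptional rows and
$\tilde a$ exceptional columns remain. Assign $\Sigma^+$ and
$\widetilde\Sigma^+$ to them, respectively. Then assign $\Sigma^*$ to $a$ further
columns and $\widetilde\Sigma^*$ to $\tilde a$ further rows. This is possible
because $m+r+a+\tilde a<\eta n/2$.

There remain $n':=n-m-r-a-\tilde a\ge n/2$ rows and as many columns, none of
them exceptional. Assign $S^*$ to $\lfloor n'/2\rfloor$ of the columns and
$\widetilde S$ to the others. Assign $\widetilde S^*$ to $\lceil n'/2\rceil$ of
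the rows and $S$ to the others. The last sentence of Step~2 shows that this can
be done.

By \eqref{eq:S} and \eqref{eq:Sigma}, the product of the sizes of the assigned
sets is at most
\[
 p^{2r}(36p/\eta^2)^{a+\tilde a}(4p/\ell)^{n'}
 \le p^{n-m+r}(C\eps^{1/8})^n,
\]
where we used $a+\tilde a\le200\eta^2n$. There are at most $25^n$ assignments.
Multiplying by \eqref{eq:samples} proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Consider first the damped pairs with $\En>\eta^4$. If $R\ge R_0$, write
$|\hmu|=|\hmu|^{1/3}|\hmu|^{2/3}$ and use \eqref{eq:damped} and
Proposition~\ref{prop:moment}. If $R<R_0$, use \eqref{eq:damped} and the fact
that there are $p^{2n}\le p^ne^{\eta^5nd}$ pairs. In both cases the contribution
is at most
\[
 p^n\exp(\eta^5nd-c_1\eta^4nd/3)\le p^ne^{-4\eta^5n}.
\]

Each remaining pair has positive energy, so $\eps^2/4<\En\le\eps^2$ for some
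$\eps=2^{-j}\eta^2$ with $j\ge0$. The geometric mean of \eqref{eq:damped} and
the bound in Lemma~\ref{lem:generic} gives
\[
 |\hmu(x,y)|\le p^{-2r(x,y)}\exp(-c_1nd\eps^2/8).
\]
Apply Proposition~\ref{prop:count} and sum over $r$. For fixed $\eps$, the
contribution is at most
\[
 2p^n\Bigl(C\eps^{1/16}(d\eps^2)^{1/32}e^{-c_1d\eps^2/16}\Bigr)^n
 \le p^n(C\eps^{1/16})^n.
\]
The sum over $j$ is at most $p^ne^{-n}$. Since $p^2\le e^{2\eta^5n}$ by
\eqref{eq:p}, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank}}\label{sec:rank}

\subsection{Sparse vectors in the kernel}

\begin{lemma}\label{lem:sparse}
The expected number of nonzero sparse $y\in\F^n$ with $y^TB=0$ is at most
$e^{-c'h}$.
\end{lemma}

\begin{proof}
Let $I\subset[n]$ have size $m$, where $1\le m\le\delta^2n$. Let $X_I$ count
the solutions with support exactly $I$, and put $N(I):=\bigcup_{i\in I}T_i$. We
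bound $\sum_I\E X_I$ in two parts.

\emph{Case 1: $|N(I)|\le\delta n$.}
This requires $d\le\delta n$. If $X_I\ge1$, each column in $N(I)$ has at least
two nonzero entries in the rows $I$. So
$|N(I)|\le v:=\lfloor\min(md/2,\delta n)\rfloor$. Put $\xi:=\min(md/n,\delta)$.
By Lemma~\ref{lem:local},
\[
 \P\{|N(I)|\le v\}\le\binom nv(2v/n)^{md}\le(4e\xi)^{md/2}.
\]
We also have $X_I\le p^m$ and $\binom nm\le(ed/\xi)^m$. Since $d/2-1\ge d/6$
and $p\le\delta^{-d/25}$, this case contributes at most
\[
 \sum_{m\ge1}\bigl(edp\,(4e)^{d/2}\delta^{d/2-1}\bigr)^m
 \le\sum_{m\ge1}\delta^{dm/10}\le e^{-c'h}.
\]

\emph{Case 2: $|N(I)|>\delta n$.}
Reveal the rows of $B$ indexed by $I$ one at a time. We claim that each lies in
the $\F$-span of its predecessors with conditional probability at most
$p^{-2}$. As in Odlyzko's argument \cite{Odl}, the span projects injectively
onto some $m$ coordinates. If $d\le\delta n$, it therefore contains at most
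\[
 2^d\sum_{t\le d}\binom mt\le(2e\delta n/d)^d
\]
possible rows. Each has conditional probability at most $(d/n)^d$ by
Lemma~\ref{lem:local}, and $(2e\delta)^d\le p^{-2}$. If $d>\delta n$, then
$R<R_0$ and $m\le\delta d$. Conditioning also on $A$, we bound the probability
by $2^{m-d}\le p^{-2}$, using \eqref{eq:p}. This proves the claim.

If $\kappa$ rows lie in the span of their predecessors, then $X_I\le p^\kappa$.
The claim gives $\E X_I^2\le\E p^{2\kappa}\le2^m$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
 \E X_I\mathbf 1_{\{|N(I)|>\delta n\}}
 \le2^{m/2}\,\P\{X_I\ge1,\ |N(I)|>\delta n\}^{1/2}.
\end{equation}

Now condition on $A$. Some set $J$ of $m$ columns spans the column space of the
submatrix with rows $I$. Fix a candidate $J$ and reveal its signs. Choose a
vector $y$ with support $I$ that is orthogonal to these columns, if there is
one. If $J$ spans and $X_I\ge1$, then $y$ exists and is orthogonal to every
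column. The columns in $N(I)\setminus J$ are independent, and each is orthogonal
to $y$ with probability at most $1/2$. A union bound over $J$ gives
$\binom nm2^{m-\delta n}$ as a bound for the probability in \eqref{eq:CS}. In
particular,
\begin{equation}\label{eq:wide}
 \P\{X_I\ge1,\ |N(I)|>\delta n\}
 \le\exp\bigl(C\delta^2n\log(1/\delta)-c\delta n\bigr).
\end{equation}
There are at most $\exp(C\delta^2n\log(1/\delta))$ sets $I$. By \eqref{eq:CS},
this case contributes at most $e^{-c\delta n}\le e^{-c'h}$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}(i)]
Fourier inversion gives $\P\{Bx=0\}=p^{-n}\sum_y\hmu(x,y)$ and
$\P\{y^TB=0\}=p^{-n}\sum_x\hmu(x,y)$. Hence, for any $\mathcal S\subset\F^n$,
\begin{equation}\label{eq:IE}
\begin{aligned}
 \E|\ker_pB|={}&\E|\mathcal S\cap\ker_pB|+\E|\mathcal S\cap\ker_pB^T|\\
 &-p^{-n}\sum_{x,y\in\mathcal S}\hmu(x,y)
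 +p^{-n}\sum_{x,y\notin\mathcal S}\hmu(x,y).
\end{aligned}
\end{equation}
Let $\mathcal S$ be the set of sparse vectors, including $0$. Since $B^T$ has
the law of $B$, Lemma~\ref{lem:sparse} shows that each of the first two terms is
$1+O(e^{-c'h})$. The third has modulus at most
$p^{-n}|\mathcal S|^2\le p^{-n/2}$. Every pair is damped, so the fourth has
modulus at most $e^{-\eta^5n}\le e^{-c'h}$ by Proposition~\ref{prop:main}.
Taking $c$ smaller than $c_0$ and $c'$ proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $n$ be large, and let $c$ be as in Theorem~\ref{thm:field}. Since
$h\ge\log n$, there is an odd prime $p\in[e^{ch/2},e^{ch}]$. Reduction modulo
$p$ cannot increase the rank. By Markov's inequality,
\[
 \P\{\rank(B)\le n-k\}\le\P\{|\ker_pB|\ge p^k\}\le3p^{-k}\le e^{-ckh/4}.
\]
For bounded $n$, note that $A$ contains a permutation matrix. Thus $\det B$ is a
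nonzero multilinear polynomial in the signs, and $\P\{\det B=0\}<1$. Decreasing
the constant covers these finitely many cases.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
If $d=n$, the first $k+1$ rows of $B$ coincide with probability $2^{-nk}$.
Otherwise put $a:=\min(d,n-d)\ge2$. Write $k=\alpha(a-1)+u-1$ with $\alpha\ge0$
and $1\le u<a$. Put $n_1:=n-\alpha a-u$, so that $n-n_1\le3k$.

Take a matrix in $\M_{n_1,a}$ and a fixed set $T$ of $a-u$ columns. Add $u$ new
rows and $u$ new columns. Give each new row ones in $T$ and in the new columns.
For each new column in turn, select a one from each column of $T$, using
distinct old rows, and move these ones along their rows into the new column.
There are at least $(a-u)!$ selections at each stage. The result belongs to
$\M_{n_1+u,a}$, and any given result arises in at most $((a-u)!)^u$ ways.
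Finally, take the direct sum with $\alpha$ all-ones matrices of order $a$. We
obtain at least $|\M_{n_1,a}|$ matrices in $\M_{n,a}$ in which $k$ rows repeat
earlier rows.

We have $\binom{n^2}{na}\ge\binom{n_1^2}{n_1a}$ and $n_1-a\ge n/3$. So
\eqref{eq:enum} gives
\[
 \frac{|\M_{n,a}|}{|\M_{n_1,a}|}
 \le C\binom na^{2(n-n_1)}\Bigl(1+\frac{n-n_1}{n_1-a}\Bigr)^{2n_1a}\le e^{Ckh}.
\]
Pass to complements if $d>n/2$. Then, with probability at least $e^{-Ckh}$, there
are $k$ rows of $A$ that repeat earlier rows. They do so in $B$ as well with
conditional probability at least $2^{-dk}\ge e^{-kh}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:unsigned}}\label{sec:unsigned}

In this section $3\le d\le n/2$, $p\nmid d$, and $\chi=e_p$. The signs were used
only to show that all pairs are damped and in Lemma~\ref{lem:sparse}. We replace
both uses by switchings. Let $\mathbf1$ be the all-ones vector. By regularity,
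adding a multiple of $\mathbf1$ to $x$ or $y$ does not change $|\hmu(x,y)|$.

\subsection{Energy modulo constants}

\begin{lemma}\label{lem:unsigned-energy}
There is an absolute constant $c>0$ such that, for all $x,y\in\F^n$,
\[
 |\hmu(x,y)|\le\exp\Bigl(-cnd\min_{\alpha,\alpha'\in\F}
 \En(x-\alpha\mathbf1,\,y-\alpha'\mathbf1)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $f_{ii'jj'}:=\varrho((y_i-y_{i'})(x_j-x_{j'}))$. Its average $\bar f$ over
$[n]^4$ is at least the minimum in the statement. By averaging, there is a
family $\Pi$ of disjoint pairs $(i,i')$ of rows such that
$\sum_\Pi\sum_{j,j'}f_{ii'jj'}\ge n^3\bar f/3$.

For each pair in $\Pi$, choose a uniform bijection from $T_i\setminus T_{i'}$ to
$T_{i'}\setminus T_i$. Switching any of the matched pairs $\{j,j'\}$ preserves
the joint law of $A$ and the matchings. Averaging $e_p(y^TAx)$ over these
switchings produces, for each matched pair, a factor of modulus
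\[
 \bigl|\cos\bigl(\pi(y_i-y_{i'})(x_j-x_{j'})/p\bigr)\bigr|\le e^{-f_{ii'jj'}}.
\]
Next average over the bijections, using Lemma~\ref{lem:tilt} with degree $1$ and
order $|T_i\setminus T_{i'}|\le d$. We get $|\hmu(x,y)|\le\E e^{-\Psi(A)}$, where
\[
 \Psi(A):=\frac{e^{-2}}d\sum_{(i,i')\in\Pi}\sum_{j,j'}
 f_{ii'jj'}\mathbf1_{Q(i,i',j,j')}
\]
and $Q(i,i',j,j')$ is the event that $A_{ij}=A_{i'j'}=1$ and
$A_{ij'}=A_{i'j}=0$. A switching changes $\Psi$ by at most $C$.

For $\tau\in[0,1]$, let $\P_\tau$ be proportional to $e^{-\tau\Psi}$. Let
$i,i',i''$ be distinct and $j\ne j'$. Condition on all rows except $i,i''$, and
consider a pattern on $\{i,i''\}\times\{j,j'\}$ together with the pattern
obtained by exchanging its rows. Under the uniform law they are equally likely.
Given either pattern, row $i$ occupies a uniform subset of
$(T_i\triangle T_{i''})\setminus\{j,j'\}$ of prescribed size, and the two sizes
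differ by at most $2$. Couple the two subsets to be nested. The resulting
matrices differ by at most two switchings. It follows that the
$\P_\tau$-probabilities of $Q(i,i',j,j')$ and $Q(i'',i',j,j')$ are within a
factor $C$ of each other.

The same holds for the other three indices. So all events $Q(i,i',j,j')$ with
$i\ne i'$ and $j\ne j'$ have comparable probabilities. For every $A$, the number
that occur is
\[
 \sum_{i,i'}|T_i\setminus T_{i'}|^2
 \ge n^{-2}\Bigl(\sum_{i,i'}|T_i\setminus T_{i'}|\Bigr)^2=d^2(n-d)^2\ge d^2n^2/4.
\]
Each therefore has $\P_\tau$-probability at least $cd^2/n^2$, and
$\E_\tau\Psi\ge cnd\bar f$. Integrate over $\tau$ as in Lemma~\ref{lem:tilt}.
\end{proof}

\subsection{Almost constant vectors}

Let $\mathcal S^\circ$ be the set of sums of a sparse vector and a multiple of
$\mathbf1$.

\begin{lemma}\label{lem:unsigned-sparse}
The expected number of nonzero $y\in\mathcal S^\circ$ with $y^TA=0$ is at most
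$e^{-c'h}$.
\end{lemma}

\begin{proof}
For $1\le m=|I|\le\delta^2n$, let $X_I$ count the vectors $y$ with support $I$
for which $y^TA$ is constant. Since $p\nmid d$, the quantity in the lemma is at
most $\sum_I\E X_I$. If $|N(I)|\le\delta n$, the constant is $0$, and Case~1 of
Lemma~\ref{lem:sparse} applies without change. For Case~2 it suffices to prove
\eqref{eq:wide} and the following claim: each row in $I$ lies in the span of
$\mathbf1$ and its predecessors with conditional probability at most $p^{-2}$.
This span has dimension at most $m$.

Suppose that $d>\delta n$. For $i\in I$ we have
$\sum_{i'}|T_i\setminus T_{i'}|=d(n-d)\ge dn/2$, so some $i'\notin I$ has
$|T_i\setminus T_{i'}|\ge d/4$. For such an $i'$, given all rows except $i,i'$,
row $i$ is uniform among at least $2^{d/4}$ vectors. The span contains at most
$2^m$ zero-one vectors. A union bound over $i'$ shows that the probability in
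the claim is at most $n2^{m-d/4}\le2^{-d/5}\le p^{-2}$. This also gives
$\P\{X_I\ge1\}\le m2^{-d/5}$, and hence \eqref{eq:wide}.

Suppose that $d\le\delta n$. The claim follows from Lemma~\ref{lem:local} as
before, with bound $(e\delta n/d)^d(2d/n)^d\le p^{-2}$. To prove
\eqref{eq:wide}, call a pair of columns \emph{useful} if they differ both in a
row of $I$ and in a row outside $I$. Let $j\in N(I)$. All but at most $d$
columns differ from column $j$ in a row of $I$. At least $n-m-d$ rows outside
$I$ vanish in column $j$, and their ones meet at least $n-m-d$ columns. So $j$
lies in at least $n/2$ useful pairs. If $|N(I)|>\delta n$, a uniform maximum
matching of the columns thus contains at least $\delta n/4$ useful pairs on
average, and at least $\delta n/8$ with probability at least $\delta/4$. At the
cost of a factor $4/\delta$, we may fix the matching and require that it contain
at least $\delta n/8$ useful pairs.

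Condition on the sum of the two columns in each matched pair. This determines
which pairs are useful. In each pair, independently, the rows where the columns
differ are split uniformly into two halves. Some set $J$ of $m+1$ columns
affinely spans all columns of the submatrix with rows $I$. Fix a candidate $J$
and reveal the pairs meeting it. Choose $y$ with support $I$ such that $y^TA$ is
constant on $J$, if there is one. If $J$ spans and $X_I\ge1$, then $y$ exists
and $y^TA$ takes the same value in every column.

An unrevealed useful pair meets this requirement with probability at most $3/4$.
Indeed, fix rows $i\in I$ and $i'\notin I$ in which its columns differ. They lie
in opposite halves with probability at least $1/2$, and exchanging them then
changes both coordinates of $y^TA$ by $\pm y_i\ne0$. Consequently
\[
 \P\{X_I\ge1,\ |N(I)|>\delta n\}
 \le\frac4\delta\binom n{m+1}(3/4)^{\delta n/8-m-1},
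\]
which implies \eqref{eq:wide}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}(ii)]
Use \eqref{eq:IE} with $A$ and $\mathcal S^\circ$ in place of $B$ and
$\mathcal S$. By Lemma~\ref{lem:unsigned-sparse}, the first two terms are
$1+O(e^{-c'h})$. The third has modulus at most
$p^{-n}|\mathcal S^\circ|^2\le p^{-n/2}$. By Lemma~\ref{lem:unsigned-energy},
every pair $x,y\notin\mathcal S^\circ$ can be shifted by constants to a damped
pair in which neither vector is sparse. This preserves $|\hmu|$, and each pair
has $p^2$ shifts. Proposition~\ref{prop:main} thus bounds the fourth term by
$e^{-\eta^5n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unsigned}]
The real kernels of $A$ and $\mathbf1\mathbf1^T-A$ are both orthogonal to
$\mathbf1$, and hence coincide. So we may assume $d\le n/2$. For large $n$, the
interval $[e^{ch/2},e^{ch}]$ contains more than $\log_2n$ odd primes, and one of
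them does not divide $d$. With this prime $p$,
\[
 \P\{\rank(A)\le n-k\}\le3p^{-k}\le e^{-ckh/4}\le\binom nd^{-ck/4}.\qedhere
\]
\end{proof}

\end{document}
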